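\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
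\newcommand{\lra}{\longrightarrow}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\loc}{loc}

\begin{document}

\title{Pseudo-nullity of the fine Selmer groups of residually abelian Galois modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnotesize\noindent
Let $p\geq 5$ split as $\fp\bar\fp$ in an imaginary quadratic field $K$. We consider Galois modules over a complete Noetherian local ring whose residual representations have abelian semisimplification over $K$. We show that, for almost all $\Zp^d$-extensions of a ray class field $K(\ff\fp^n)$ with $n$ large, the dual fine Selmer group is finitely generated over the coefficient ring. It is therefore pseudo-null over the compositum of the $\Zp$-extensions of this field, and over every larger admissible extension unramified outside $\ff\fp$. The result is unconditional, and it applies to every elliptic curve over $\Q$ with a rational $p$-isogeny.
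\end{abstract}

\section{Introduction}

Let $p$ be an odd prime, $F$ a number field and $\tilde F$ the compositum of the $\Zp$-extensions of $F$. Greenberg \cite{Gr} conjectured that the unramified Iwasawa module of $\tilde F$ is pseudo-null. Conjecture B of Coates and Sujatha \cite{CS} predicts the same for the dual fine Selmer group of an elliptic curve over an admissible $p$-adic Lie extension of dimension at least two. Jha \cite{Jh} extended the prediction to modular forms and Hida families, and Lim \cite[Question B]{Lim} raised it for a general Galois module $T$. The examples of Hachimori and Sharifi \cite{HS} show that it cannot hold for all modules over all extensions.

The companion Conjecture A, which concerns the cyclotomic $\Zp$-extension, is known for large classes of modules. It follows from the theorem of Ferrero and Washington \cite{FW} when the residual representation has abelian semisimplification over $\Q$ (see \cite{CS} and \cite[Theorem 3.5]{Lim}). Geng and Zhai \cite{GZ} have recently proved it for each elliptic curve over $\Q$ at all but finitely many primes. By contrast, the cases of Conjecture B that we have found in the literature rest on numerical verification or on the smallness of some Iwasawa invariant (see for instance \cite{Oc, Jh, LP}). The results of \cite{Lim} carry pseudo-nullity from one module or extension to another, but they need a known case to start from.

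In this paper we prove pseudo-nullity for all residually abelian modules over an explicit family of extensions. Suppose that $p\geq5$ splits as $\fp\bar\fp$ in an imaginary quadratic field $K$. Let $\ff$ be any ideal prime to $\fp$ and divisible by $\bar\fp$, let $F_n$ be the ray class field $K(\ff\fp^n)$, and let $S$ consist of the primes dividing $\ff\fp\infty$. Let $T$ be unramified outside $S$, and suppose that its residual representation is unipotent over $F_n$. Our main result (Theorem \ref{main}) says that if $n$ is large, then the dual fine Selmer group of $T$ over almost any $\Zp^d$-extension of $F_n$ is \emph{finitely generated over the coefficient ring}. Here $d$ may be as large as a fixed positive multiple of $[F_n:\Q]$, and neither the lower bound for $n$ nor the exceptional set depends on $T$.

It follows that the dual fine Selmer group is pseudo-null over $\tilde F_n$, and over every $S$-admissible extension containing $\tilde F_n$, solvable or not (Corollary \ref{conjB}). This covers every elliptic curve over $\Q$ with a rational $p$-isogeny, whatever its rank and its bad reduction. It also covers CM curves over $\Q$ at ordinary primes, and residually reducible Hida families. Taking $T=\Zp(1)$, we obtain Greenberg's conjecture for every finite $p$-extension of $F_n$ unramified outside $S$ (Corollary \ref{ggc}). These fields are in general not abelian over $K$, and they may be ramified at any primes fixed in advance.

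We do not prove Conjecture B in full. In particular, our extensions include $\tilde F_n(A[p^\infty])$ for the elliptic curves $A$ above, but not the division tower $\Q(A[p^\infty])$ alone. The vanishing of cyclotomic $\mu$-invariants is neither assumed nor proved in the main theorem.

We now describe the method. McCallum and Sharifi \cite{MS} discovered that nonzero cup products of units force pseudo-nullity, and Sharifi \cite{Sh} applied this to $\Q(\mu_p)$ for $p<1000$. We show that the cup product pairing over $F_n$, followed by any nonzero functional, has rank growing linearly with $[F_n:\Q]$. The target of the pairing stays bounded, by the theorem of Gillard \cite{Gi} and Schneps \cite{Sc}. If a functional killed all cup products of universal norms, then it would also kill the cup products of elliptic units of an auxiliary prime level $\ell$. This comes from a relation on the square of a CM elliptic curve. A computation with Kolyvagin's derivative operator, in the manner of \cite{Ru}, shows that this is impossible for a suitable $\ell$.

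The relation belongs to the circle of ideas of Goncharov \cite{Go}, Sharifi--Venkatesh \cite{SV} and Lecouturier--Sharifi--Shih--Wang \cite{LSSW}. We take from \cite{SV} the principle that a class fixed by trace maps is determined by its residues. We use Vaserstein's theorem to stay within $\fp$-power level, which is parallel to generating the homology of a modular curve by symbols with prime power denominators, as in \cite{KS}. To allow ramification away from $p$, we must bound the Iwasawa module in which tame ramification is permitted, and this module is often not pseudo-null. We therefore carry out the whole argument in cohomology with a modulus, evaluating the relation on cycles which vanish at the tame primes.

The paper is arranged as follows. Section \ref{fine} reduces the problem to a statement on cup products, and Section \ref{units} introduces the elliptic units. The relation is proved in Section \ref{relation}, and the ranks are estimated in Section \ref{ranks}. The main theorem is deduced in Section \ref{pseudo} and illustrated in Section \ref{examples}. In Section \ref{complement} we show that, over a fixed cyclotomic field, tame ramification does produce negative answers to Question B.

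\section{Fine Selmer groups}\label{fine}

Until the end of Section \ref{examples}, we keep $p$, $K$, $\fp$, $\ff$, $S$ and $F_n=K(\ff\fp^n)$ for $n\geq1$ as in the introduction. We write $\cO$ for the ring of integers of $K$. We write $\Sigma$ for the set of finite primes in $S$ not dividing $p$, in whichever field is under discussion. The field $F_1$ contains $\mu_p$. We fix a generator $\zeta$ of $\mu_p$ and use it to identify the twists of $\Fp$ over $F_1$. The maximal extension of $K$ unramified outside $S$ is denoted $F_S$, and $G_S(L)=\Gal(F_S/L)$.

Let $R$ be a commutative complete Noetherian local ring, with maximal ideal $\m$ and finite residue field of characteristic $p$. Let $T$ be a finitely generated $R$-module with a continuous $R$-linear action of $G_S(F_n)$. We call $T$ \emph{residually unipotent} if this group acts on $T/\m T$ through a $p$-group. For $F_n\subseteq F_\infty\subseteq F_S$, the fine Selmer group consists of the classes in $H^1(G_S(F_\infty),T^\vee(1))$ which are locally trivial at all primes in $S$. Its Pontryagin dual is denoted $Y_S(T/F_\infty)$. If $F_\infty/F_n$ is Galois with group $G$, then Poitou--Tate duality and Shapiro's lemma give
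\begin{equation}\label{PT}
Y_S(T/F_\infty)=\ker\Big(H^2(G_S(F_n),T\ps G)\lra\bigoplus_{v\in S}H^2(F_{n,v},T\ps G)\Big).
\end{equation}
The extension is \emph{$S$-admissible} if it contains the cyclotomic $\Zp$-extension and $G$ is a torsion-free pro-$p$ $p$-adic Lie group.

For a finite extension $L$ of $F_n$, put $X_L=\operatorname{Spec}\cO_L[1/p]$, and let $j$ be the inclusion of $X_L\setminus\Sigma$. For a finite $p$-primary $G_S(F_n)$-module $M$, we define
\[ H^i_\Sigma(L,M)=H^i(X_L,j_!M), \]
and we extend the definition to compact modules by inverse limits. If $L\subseteq F_S$, there is a long exact sequence
\begin{equation}\label{les}
\cdots\lra H^i_\Sigma(L,M)\lra H^i(G_S(L),M)\lra\bigoplus_{v\in\Sigma}H^i(L_v,M)\lra\cdots
\end{equation}
(see \cite[II.2]{Mi}). We write $a\equiv1\pmod\Sigma$ if $a$ is congruent to $1$ modulo each prime in $\Sigma$. A $p$-unit with this property has a Kummer class in $H^1_\Sigma(L,\Zp(1))$. If $b$ is any $p$-unit, we obtain a class $a\cup b\in H^2_\Sigma(L,\Zp(2))$.

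\begin{lem}\label{duality}
$(a)$ The functor $H^2_\Sigma(F_n,-)$ is right exact.

$(b)$ There is an exact sequence
\[ 0\lra\Fp\lra\bigoplus_{v\mid p}\Fp\lra H^2_\Sigma(F_n,\mu_p^{\otimes2})^\vee\lra H^1(G_S(F_n),\Fp)\lra\bigoplus_{v\mid p}H^1(F_{n,v},\Fp). \]
The first map is diagonal, and the second sends $(c_v)$ to $\sum c_v\inv_v$. If the third sends $x$ to $\chi$, then for $\fl\notin S$ the value of $x$ on the Gysin image of $\zeta\in H^0(\fl,\mu_p)$ is $\chi(\mathrm{Frob}_\fl)$.
\end{lem}

\begin{proof}
Since $S\setminus\Sigma$ contains a finite prime, the localization map in \eqref{les} is onto for $i=2$. As $G_S(F_n)$ has $p$-cohomological dimension at most two, $H^3_\Sigma$ vanishes. This gives (a). Statement (b) is Artin--Verdier duality \cite[II.3]{Mi}.
\end{proof}

The next lemma is the form in which we use the idea of \cite{MS}.

\begin{lem}\label{criterion}
Let $y_1,\dots,y_d\in H^1(X_{F_n},\Zp)$ be independent modulo $p$, and let $\cN/F_n$ be the $\Zp^d$-extension which they define. Suppose that the map
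\begin{equation}\label{onto}
H^1_\Sigma(F_n,\Fp)\lra H^2_\Sigma(F_n,\Fp)^d,\qquad a\longmapsto(a\cup y_i)_i
\end{equation}
is surjective. Then the primes above $p$ are finitely decomposed in $\cN$. Moreover, let $T$ be residually unipotent, and let $F_\infty$ be a pro-$p$ $p$-adic Lie extension of $F_n$ with $\cN\subseteq F_\infty\subseteq F_S$. Then $Y_S(T/F_\infty)$ is finitely generated over $R\ps{\Gal(F_\infty/\cN)}$.
\end{lem}

\begin{proof}
Put $\Delta=\Gal(\cN/F_n)$, let $I$ be the augmentation ideal of $\Fp\ps\Delta$, and put $M=H^2_\Sigma(F_n,\Fp\ps\Delta)$. Up to sign, \eqref{onto} is the connecting map of
\[ 0\lra I/I^2\lra\Fp\ps\Delta/I^2\lra\Fp\lra0. \]
Right exactness therefore gives $M/I^2M=M/IM$. By Nakayama's lemma $IM=0$, and so $M$ is finite. By \eqref{les} and Poitou--Tate duality, $M$ maps onto the kernel of $\bigoplus_{v\mid p}\Fp\ps{\Delta/\Delta_v}\to\Fp$. Hence each decomposition group $\Delta_v$ with $v\mid p$ is open.

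Now put $G=\Gal(F_\infty/F_n)$ and $G'=\Gal(F_\infty/\cN)$. The quotient of the compact module $H^2_\Sigma(F_n,T\ps G)$ by the maximal ideal of $R\ps{G'}$ is $H^2_\Sigma(F_n,(T/\m T)\ps\Delta)$. This is finite, since $T/\m T$ is a successive extension of copies of $\Fp$. Thus $H^2_\Sigma(F_n,T\ps G)$ is finitely generated over the Noetherian ring $R\ps{G'}$. By \eqref{PT} and \eqref{les}, it has $Y_S(T/F_\infty)$ as a subquotient.
\end{proof}

\section{Elliptic units}\label{units}

Put $\mathcal F=\bigcup F_n$, $\cG=\Gal(\mathcal F/K)$ and $G_n=\Gal(F_n/K)$. Then $\mathcal F/F_1$ is a $\Zp$-extension in which every finite prime is finitely decomposed. From now on, ``bounded'' means bounded independently of $n$.

We use the theorem of Gillard \cite{Gi}, proved also by Schneps \cite{Sc} for class number one, in both of its forms (see \cite[III.2]{dS} and \cite{OV}). The first says that the maximal abelian pro-$p$ extension of $\mathcal F$ unramified outside $\fp$ has Galois group finitely generated over $\Zp$. The second says that the measure $\mu(\ff)$ on $\cG$ constructed in \cite[II.4.12]{dS} has vanishing $\mu$-invariant at every character of the torsion subgroup of $\cG$.

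By the first form, the $p$-ranks of the class groups of the $F_n$ are bounded. The number of primes in $S$ is bounded as well. Hence the groups $H^2(G_S(F_n),\mu_p)$ have bounded dimension, and by \eqref{les} so do the groups
\[ V_n=H^2_\Sigma(F_n,\mu_p^{\otimes2}). \]
The corestriction maps between them are onto by Lemma \ref{duality}(a). We fix $m\geq1$ such that $V_n\to V_m$ is an isomorphism for all $n\geq m$. We put
\[ \Gamma=\Gal(\mathcal F/F_m),\qquad \Omega=\Fp\ps\cG,\qquad \Omega_0=\Fp\ps\Gamma=\Fp\ps t,\qquad \bH=\varprojlim H^1(X_{F_n},\mu_p). \]
Let $\cQ$ be the fraction field of $\Omega_0$. Tensor products with $\cQ$ are taken over $\Omega_0$.

Choose an elliptic curve $E$ over $K(\ff)$, with complex multiplication by $\cO$, such that $K(\ff)(E[\mathfrak g])=K(\mathfrak g)$ whenever $\ff\mid\mathfrak g$ (see \cite[II.1]{dS}). Since $E[p]$ is rational over $F_1$, the curve has good reduction on $X_{F_1}$. The \emph{level} of a torsion point is the exponent of $\fp$ in its annihilator.

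Choose an ideal $\fa\neq\cO$, and integral representatives $\fb$ of the ideal classes which are prime to $\fa$ and include $\cO$. We take all their norms prime to $6p\Nm\ff$, and we let $\fd$ be the product of all these ideals. If $\mathsf L$ is a period lattice of $E$, let $\theta_\fb(z)$ be the function $\Theta(z;\fb^{-1}\mathsf L,\fa)$ of \cite[II.2]{dS}, and put $\theta=\theta_\cO$. These are rational functions on $E$ over $K(\ff)$, with divisors supported on $E[\fd]$. We recall two properties from \cite[II.2.3 and II.2.4]{dS}.

\smallskip
(E1) If $s\in\cO$ is prime to $\fd$, then $\prod_{w\in E[s]}\theta_\fb(z+w)=\theta_\fb(sz)$.

\smallskip
(E2) If $P$ is a torsion point of positive level and of order prime to $\fd$, then $\theta_\fb(P)$ is a $p$-unit. Each element of $\Gal(K^{\mathrm{ab}}/K)$ acts by $\theta_\fb(P)\mapsto\theta_{\fb'}(P')$, for some $\fb'$ and some $\cO$-linear automorphism $P\mapsto P'$ of the prime-to-$\fd$ torsion.

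\smallskip
In particular, the divisor of $\theta_\fb$ on the smooth model of $E$ has no vertical component away from $p\Nm\fd$.

Let $\varpi\equiv1\pmod{\ff\fd}$ generate $\fp^h$ for some $h\geq1$. If $P\in E[\ff\fp^\infty]$ has level $n\geq1$, then the solutions of $\varpi P'=P$ form one orbit under $\Gal(F_{n+h}/F_n)$. By (E1), the value $\theta_\fb(P)$ is therefore the $n$th term of a norm compatible sequence of $p$-units. For positive multiples $n$ of $h$, fix points $Q_n$ with annihilator $\ff\fp^n$ such that $\varpi Q_{n+h}=Q_n$. The values $\theta(Q_n)$ define an element $u\in\bH$.

We need a variant of $u$ which is congruent to $1$ modulo $\Sigma$ for a geometric reason. For each prime $v$ of $K$ in $\Sigma$, let $\pi_v$ generate a power of $v$. We require that $\pi_v$ be divisible by the $v$-part of $\ff$, and congruent to $1$ modulo the remaining part of $\ff\fp^m$. Put $\fn=\prod_v(\pi_v)$. For $f=\theta_\fb$, we define
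\[ f^\natural=\prod_v\big([\pi_v]^*-\Nm\pi_v\big)\cdot f, \]
where the operators act on the multiplicative group of functions. By (E1) we have
\begin{equation}\label{natural}
f^\natural(z)=\prod_{w\in E[\fn]}f(z+w)^{k(w)},
\end{equation}
where the cycle $\sum k(w)[w]$ is the convolution of the cycles $E[\pi_v]-\Nm\pi_v\cdot[0]$. All points of $E[\pi_v]$ reduce to $0$ above $v$. Hence \emph{this cycle specializes to zero at every prime in $\Sigma$}, and $f^\natural(P)\equiv1\pmod\Sigma$ for $P$ as in (E2). The values $\eta_n=\theta^\natural(Q_n)$ define a norm compatible sequence $\eta$.

\begin{lem}\label{free}
After replacing the $\pi_v$ by suitable powers, the following hold.

$(a)$ The $\Omega\otimes\cQ$-module $\bH\otimes\cQ$ is free with basis $\eta$. Localization at the primes above $\fp$ is injective on it.

$(b)$ The kernel of the map $\Fp[G_n]\to F_n^\times/p$, $\rho\mapsto\rho\eta_n$, has bounded dimension.
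\end{lem}

\begin{proof}
The Coleman map at the primes above $\fp$ sends a conjugate of the sequence $(\theta(Q_n))$ to $12(\sigma_\fa-\Nm\fa)\mu(\ff)$; see \cite[II.4.12 and III.1]{dS}. By Gillard's theorem, this measure is not a zero divisor modulo $p$. Hence the localization of $u$ above $\fp$ generates a free $\Omega$-module. On the other hand, $\bH\otimes\cQ$ has dimension $[F_m:K]$, by the Euler characteristic formula and the boundedness of $H^2$. So (a) holds with $u$ in place of $\eta$.

Multiplication by $\pi_v$ acts on $\pi_vE[\ff\fp^\infty]$ as an element $\gamma_v\neq1$ of $\Gamma$. Replace $\pi_v$ by $\pi_v^{r_v}$ with $r_v\geq1$, and expand the product defining $\theta^\natural$. Up to a factor in $\Fp^\times$, we find that
\[ \eta=\Phi\big((\gamma_v/\Nm\pi_v)^{r_v}:v\in\Sigma\big)\,u, \]
where $\Phi$ is a polynomial over $\Omega\otimes\cQ$ which has constant term $1$ and does not depend on the $r_v$. The norm of $\Phi$ to $\cQ$ is a nonzero polynomial, and each variable takes infinitely many values in $\cQ$. So we can choose the $r_v$ to make the value of $\Phi$ a unit. This proves (a).

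For (b), note that $\Omega\eta$ is free and has finite index in $\bH$, and that $\bH/t^{p^{n-m}}\bH$ injects into $F_n^\times/p$. The kernel in question thus has order at most $[\bH:\Omega\eta]$.
\end{proof}

We fix such $\pi_v$ and put $\fc=(\fd\fn)^2$. Replacing $\varpi$ by a power, we may assume that $\varpi\equiv1\pmod\fc$.

\section{A relation between cup products}\label{relation}

For a functional $x\in V_m^\vee$ and a finite extension $L/F_m$, we put $x_L=x\circ\Cor_{L/F_m}$, and we abbreviate $x_{F_n}$ to $x_n$. We call $x$ \emph{degenerate} if
\[ x_n(a_n\cup b_n)=0\quad\text{for all } n\geq m \]
whenever $(a_n)$ and $(b_n)$ are norm compatible sequences of $p$-units with $a_n\equiv1\pmod\Sigma$.

In this section, $f$ and $g$ are two of the functions $\theta_\fb$. We also fix a prime $\ell=(\lambda)$ of $K$, with $\lambda\equiv1\pmod\fc$ and with $\Nm\ell$ prime to $p\Nm(\ff\fd)$. Our aim is the following proposition.

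\begin{prop}\label{rigid}
Suppose that $x$ is degenerate. Let $P_1,P_2\in E[\ff\fp^\infty]$ have level $n\geq m$, and let $w_1,w_2$ be nonzero points of $E[\ell]$. Then
\[ x_{F_n(E[\ell])}\big(f^\natural(P_1+w_1)\cup g(P_2+w_2)\big)=0. \]
\end{prop}

We prepare the proof with two lemmas. Let $X$ be a sufficiently small open subscheme of $X_{F_m}$ containing $\Sigma$, and let $\cE/X$ be the smooth model of $E$. Put $B=(\cE[\fd]\times\cE)\cup(\cE\times\cE[\fd])$ and
\[ \Theta=f(z_1)\cup g(z_2)\in H^2(\cE^2\setminus B,\Zp(2)). \]
A matrix $\beta\in M_2(\cO)$ whose determinant has norm invertible on $X$ defines a finite \'etale map $\cE^2\to\cE^2$. The trace $\beta_*\Theta$ is then a class on $\cE^2\setminus\beta B$.

\begin{lem}\label{chain}
Let $\alpha\in M_2(\cO)$ satisfy $\alpha\equiv1\pmod\fc$ and $\det\alpha=\lambda$, and suppose that both columns of $\alpha$ are unimodular. Then there are finitely many $\beta_i\in M_2(\cO)$, with $\beta_i\equiv1\pmod{\fd\fn}$ and with $\det\beta_i$ a power of $\varpi$, such that
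\[ \alpha_*\Theta=\sum_i\pm\beta_{i*}\Theta \]
on the complement of $\alpha B\cup\bigcup_i\beta_iB$. The same holds if each $\beta_i$ is multiplied by a power of $\varpi$.
\end{lem}

\begin{proof}
Let $U\subseteq\cE^2$ be the complement of a horizontal divisor. We have $H^0(Z,\Zp(1))=0$ for each open part $Z$ of this divisor. Purity \cite{Fu} therefore shows that $H^2(\cE^2,\Zp(2))$ injects into $H^2(U,\Zp(2))$, with image the classes without residues. In the same way, restriction from $U$ to a smaller such open set is injective.

By (E1) and the projection formula, $[s]_*\Theta=\Theta$ for scalars $s$ prime to $\fd$. This gives the last assertion. The residue of $\Theta$ is $r_1-r_2$, where $r_1$ is given by the functions $g^{\ord_Pf}$ on the curves $P\times E$, and $r_2$ by the functions $f^{\ord_Pg}$ on the curves $E\times P$, for $P\in E[\fd]$. Both $r_1$ and $r_2$ are fixed by $[\varpi]_*$.

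Put $\cO'=\cO[1/\varpi]$. For $\gamma\in\mathrm{SL}_2(\cO')$ with $\gamma\equiv1\pmod{\fd\fn}$, we can thus define $\gamma_*=(\varpi^k\gamma)_*$ on $\Theta$, $r_1$ and $r_2$, for any large $k$. Such a matrix fixes $E[\fd]^2$ pointwise. Hence $\gamma_*r_1$ depends only on the second column of $\gamma$, and $\gamma_*r_2$ only on the first column. The same formulas in terms of the columns give $\alpha_*r_1$ and $\alpha_*r_2$.

Let $\mathsf E$ be the group generated by the upper and lower unipotent matrices with off-diagonal entry in $\fd\fn\cO'$. Let $\mathsf R$ be the group generated by the residues of the classes $\gamma_*\Theta$ with $\gamma\in\mathsf E$. For $\gamma\in\mathsf E$, the elements $\gamma_*r_1$ and $\gamma_*r_2$ have the same class modulo $\mathsf R$. Multiplying $\gamma$ on the right by a generator of $\mathsf E$ preserves one column. So this class is independent of $\gamma$.

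The ring $\cO'$ is obtained by inverting a finite prime. Vaserstein's theorem \cite{Va} (see also \cite{Lie}) therefore says that $\mathsf E$ contains every element of $\mathrm{SL}_2(\cO')$ congruent to $1$ modulo $(\fd\fn)^2=\fc$. Each column of $\alpha$ is the corresponding column of such an element. Hence $\alpha_*r_1-\alpha_*r_2\in\mathsf R$. In other words, some class $\Xi=\alpha_*\Theta-\sum\pm\beta_{i*}\Theta$ has no residues. It lies in $H^2(\cE^2,\Zp(2))$, and it is fixed by the maps $[s]_*$.

Finally, consider the Leray spectral sequence of $\cE^2\to X$. Up to twist, the $i$th direct image is $\bigwedge^{4-i}(T_\fp E^2\oplus T_{\bar\fp}E^2)$. On it, $[s]_*$ acts through the characters $s^a\bar s^b$ with $a+b=4-i$ and $0\leq a,b\leq2$. For $i\leq2$, each of these is a nontrivial character of $(\cO/p)^\times$, because $p\geq5$. Take finitely many $s$ representing $(\cO/p)^\times$, with norms prime to $\Nm(\ff\fd)$. The elements $[s]_*-1$ generate the unit ideal in the algebra through which the $[s]_*$ act on each term of total degree two. Hence $\Xi=0$.
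\end{proof}

Next we explain how to evaluate such classes while keeping track of the modulus. Let $X$ now be an open subscheme of some $X_L$ containing $\Sigma$, and let $U\subseteq\cE^2_X$ be open. We call a cycle $Z$ on $U$ a \emph{$\Sigma$-cycle} if its components are finite and surjective over $X$, and if it specializes to zero at each prime in $\Sigma$.

\begin{lem}\label{cycles}
A $\Sigma$-cycle $Z$ defines a homomorphism
\[ H^2(U,\Zp(2))\lra H^2(X,j_!\Zp(2)),\qquad\Psi\longmapsto\Psi(Z), \]
which is additive in $Z$. For finite \'etale $\beta$ one has $(\beta_*\Psi)(Z)=\Psi(\beta^*Z)$. Pushing a cycle forward from a finite extension of $L$ corresponds to corestriction. Finally, let $P_1,P_2\in E(L)$ be torsion points as in $(E2)$, and put
\[ Z(P_1,P_2)=\sum_{w\in E[\fn]}k(w)\,[(P_1+w,P_2)]. \]
Then $\Theta(Z(P_1,P_2))=f^\natural(P_1)\cup g(P_2)$.
\end{lem}

\begin{proof}
Let $\pi$ be the projection from the support of $Z$ to $X$. Add up the trace maps of the normalized components, with their multiplicities. We get a map of sheaves $\pi_*(\Z/p^r)\to\Z/p^r$. On each stalk, it is the sum weighted by the multiplicities of the specialized cycle. It therefore factors uniquely through the subsheaf $j_!(\Z/p^r)$, and this defines $\Psi(Z)$. The compatibilities amount to equalities of maps to a constant sheaf on $X$, so they can be checked at the generic point.

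In the same way, the weighted norm $\pi_*\mathbb G_m\to\mathbb G_m$ takes values in the sheaf of units congruent to $1$ modulo $\Sigma$, and it is compatible with the Kummer sequences. On $Z(P_1,P_2)$, the function $g(z_2)$ is pulled back from $X$. The last formula now follows from \eqref{natural} and the projection formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
We first note that if $P_1',P_2'\in E[\ff\fp^k]$ both have level at least $m$, then
\begin{equation}\label{vanish}
x_k\big(f^\natural(P_1')\cup g(P_2')\big)=0.
\end{equation}
Indeed, if $k$ exceeds both levels, then the class is restricted from $F_{k-1}$, and its corestriction is a multiple of $p$. Otherwise, the projection formula brings us to the smaller of the two levels, where the degeneracy of $x$ applies.

Let $C\subset E[\ell]^2$ be an $\cO/\ell$-line other than the two axes. Choose $\delta\in\mathrm{SL}_2(\cO)$ with $\delta\equiv1\pmod\fc$ and $\delta C=E[\ell]\times0$. The matrix $\alpha=\mathrm{diag}(\lambda,1)\delta$ has kernel $C$. Its columns are unimodular, because $C$ is not an axis. Let the $\beta_i$ be as in Lemma \ref{chain}, scaled so that the nonzero entries of $\beta_i^{-1}\alpha$ have $\fp$-adic valuation at most $0$.

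Let $z=(P_1,P_2')$, where $P_2'\in E[\ff\fp^\infty]$ has level $k\geq n$. We claim that if $k$ is large, then both coordinates of every $z'\in\beta_i^{-1}(\alpha z)$ have level at least $m$. Identify $E[\fp^\infty]$ with $K_\fp/\cO_\fp$. Since $\alpha$ is invertible at $\fp$, the $\fp$-part of such a coordinate is represented by $a_1t_1+a_2t_2$. Here $(a_1,a_2)$ is a row of $\beta_i^{-1}\alpha$, and $t_1$, $t_2$ have valuations $-n$, $-k$. If $a_2=0$, the valuation is at most $-n$. If $a_2\neq0$, it tends to $-\infty$ with $k$. This proves the claim.

Now evaluate the relation of Lemma \ref{chain} on $Z(\alpha z)$ over $F_k$. This is legitimate, since a point of positive level is disjoint from $\cE[\fd]$. All the matrices fix $E[\fn]^2$ pointwise, so the pullback of $Z(\alpha z)$ under each of them is the sum of the cycles $Z(z')$ over the preimages $z'$ of $\alpha z$. The set $C\setminus\{0\}$ is a single Galois orbit. For any $(w_1,w_2')$ in it, we obtain
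\begin{multline*}
f^\natural(P_1)\cup g(P_2')+\Cor_{F_k(E[\ell])/F_k}\big(f^\natural(P_1+w_1)\cup g(P_2'+w_2')\big)\\
=\sum_i\sum_{z'}\pm\Cor_{F_k(z')/F_k}\big(f^\natural(z_1')\cup g(z_2')\big),
\end{multline*}
where $z'$ runs over the closed points of $\beta_i^{-1}(\alpha z)$. Every term is defined in $H^2_\Sigma(F_k,\Zp(2))$. This group injects into $H^2(X,j_!\Zp(2))$, because $H^0(-,\Zp(1))$ vanishes for finite fields. So the identity holds in $H^2_\Sigma(F_k,\Zp(2))$. Each $z'$ lies in $E[\ff\fp^\infty]^2$, and so each $F_k(z')$ is a layer of $\mathcal F$. By \eqref{vanish}, we conclude that
\[ x_{F_k(E[\ell])}\big(f^\natural(P_1+w_1)\cup g(P_2'+w_2')\big)=0. \]

There are only finitely many lines $C$. We may thus take $k=n+rh$ large enough for all of them, and then choose $P_2'$ and $w_2'$ with $\varpi^r(P_2'+w_2')=P_2+w_2$. By (E1), the norm of $g(P_2'+w_2')$ to $F_n(E[\ell])$ is $g(P_2+w_2)$. The proposition follows from the projection formula.
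\end{proof}

\section{Ranks of cup product pairings}\label{ranks}

The main result of this section is the following.

\begin{thm}\label{rank}
The only degenerate functional is $x=0$. Consequently, there is a constant $e_0\geq 0$ with the following property. For every $n\geq m$ and every nonzero $x\in V_n^\vee$, the pairing
\[ H^1_\Sigma(F_n,\Fp)\times H^1(X_{F_n},\Fp)\lra\Fp,\qquad(a,y)\longmapsto x(a\cup y) \]
has rank at least $p^{n-m}-e_0$.
\end{thm}

We begin by choosing the auxiliary prime. Let $n\geq m$ be a multiple of $h$, and put $F_n'=K(\fc\ff\fp^n)$. Let $A$ be a finite $G_n$-stable subgroup of $F_n^\times/p$ containing $\eta_n$ and the other elements named below. We call a homomorphism $\psi\colon A\to\Fp$ \emph{allowed} if it kills the elements which become $p$th powers in $F_n'$. Since $[F_n':F_n]$ is bounded, Lemma \ref{free}(b) has the following consequence.

\smallskip
$(*)$ Let $\psi$ run over the allowed homomorphisms which kill a given set of bounded size. Then the functions $\sigma\mapsto\psi(\sigma\eta_n)$ fill a subspace of bounded codimension in the space of $\Fp$-valued functions on $G_n$.

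\smallskip
Let $\psi$ be allowed. By Kummer theory and the Chebotarev density theorem, there is a prime $\fl$ of $F_n$ whose $p$th power residue symbol satisfies $(y/\fl)=\zeta^{\psi(y)}$ on $A$, and which lies over a prime $\ell=(\lambda)$ of $K$ with $\lambda\equiv1\pmod{\fc\ff\fp^n}$. We take $\Nm\ell$ prime to $p\Nm(\ff\fd)$. If $\omega$ is the cyclotomic character modulo $p$, then
\begin{equation}\label{symbol}
(y/\sigma^{-1}\fl)=\zeta^{\omega(\sigma)^{-1}\psi(\sigma y)}\qquad(\sigma\in G_n).
\end{equation}

For multiples $k\geq m$ of $h$, let $L_k$ be the subextension of degree $p$ in $F_k(E[\ell])/F_k$. Choose nonzero $w_k\in E[\ell]$ with $\varpi w_{k+h}=w_k$, and let $\epsilon_k$ be the norm of $\theta^\natural(Q_k+w_k)$ to $L_k$. These units are norm compatible in $k$. Let $\varphi\neq1$ be the element of $\Gal(\mathcal F/F_n)$ which acts on $E[\fp^\infty]$ as $\lambda$. By (E1), we have
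\begin{equation}\label{norm}
\Nm_{L_k/F_k}\epsilon_k=\eta_k^{\varphi-1}.
\end{equation}
Since $E[\ell]$ reduces to zero above $\ell$, we also have $\epsilon_n\equiv\eta_n^{(\Nm\ell-1)/p}$ modulo the primes above $\ell$. If $x$ is degenerate, then (E2), Proposition \ref{rigid} and the projection formula give
\begin{equation}\label{killed}
x_{L_k}(a\cup b)=0\quad\text{for all products $a$, $b$ of conjugates of $\epsilon_k$ over $K$.}
\end{equation}
Here we use that $g^\natural(z)$ is a product of powers of values $g(sz)$, with $s$ prime to $\fp\fd\ell$.

Let $\tau$ be the generator of $\Gal(L_n/F_n)$ which multiplies a uniformizer above $\fl$ by a unit congruent to $\zeta$. We identify the groups $\Gal(L_k/F_k)$ with one another, and we put $D=\sum_{i=0}^{p-1}i\tau^i$. Then $(\tau-1)D=p-\Nm$, where $\Nm=\sum\tau^i$.

\begin{lem}\label{kolyvagin}
Let $b=\rho\epsilon_n$ with $\rho\in\Z[\Gal(L_n/K)]$. Then $b^D=\delta^p/\Nm\delta$ for some $\delta\in L_n^\times$ which is a unit at $\Sigma$. For each prime $\fq\nmid p\ell$ of $F_n$, the valuation of $\delta$ is the same at all primes above $\fq$. Its valuation above $\sigma^{-1}\fl$ is congruent to $\psi(\sigma\rho\eta_n)$ modulo $p$.
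\end{lem}

\begin{proof}
By \eqref{norm} and Hilbert's Theorem 90, we have $b=\delta^{\tau-1}$ for some $\delta$. This gives the formula for $b^D$ and the assertion on $\fq$. As $L_n/F_n$ is unramified at $\Sigma$, we can multiply $\delta$ by an element of $F_n^\times$ to make it a unit there. Finally, extend $\sigma$ to $L_n$ and reduce $\sigma b=(\sigma\delta)^{\tau-1}$ modulo the prime above $\fl$. The left side becomes $(\sigma\rho\eta_n/\fl)$, and the right side becomes $\zeta^{\ord(\sigma\delta)}$.
\end{proof}

\begin{lem}\label{global}
If $x$ is degenerate, then its image in $H^1(G_S(F_m),\Fp)$ is zero.
\end{lem}

\begin{proof}
Suppose that the image is nonzero, and let $\xi\in F_m^\times/p$ be its Kummer generator. The group $\Gal(F_n'/F_m)$ is generated by inertia groups above $\fp\fd$ together with a subgroup of order prime to $p$. This is because the primes dividing $\fn$ already divide $\ff$. The character is unramified above $\fp\fd$, so $\xi$ is not a $p$th power in $F_n'$.

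Let $\psi$ be allowed, and apply Lemma \ref{kolyvagin} to $b=\epsilon_n$. Since $\Nm b=1$, we have
\[ \Cor_{L_n/F_n}(b\cup b^D)=p\,\Cor_{L_n/F_n}(b\cup\delta) \]
in $H^2(X,j_!\Zp(2))$, for a small open $X\subseteq X_{F_n}$ containing $\Sigma$. At a prime $\fq\nmid p\ell$, the residue of $\Cor(b\cup\delta)$ is a power of $\Nm b$, and so it is trivial. At $\sigma^{-1}\fl$, the residue is
\[ (\eta_n/\sigma^{-1}\fl)^{\pm\psi(\sigma\eta_n)}\in\mu_p. \]
Compare the localization sequences for the three terms of $0\to\Zp(2)\to\Zp(2)\to\mu_p^{\otimes2}\to0$. They show that $\Cor(b\cup b^D)$ is, modulo $p$ and up to sign, the sum of the Gysin images of these residues. Now \eqref{killed}, \eqref{symbol} and Lemma \ref{duality}(b) give
\[ \sum_{\sigma\in G_n}\omega(\sigma)^{-2}\,\psi(\sigma\xi)\,\psi(\sigma\eta_n)^2=0. \]

This cubic form vanishes for all allowed $\psi$. As $p\geq5$, so does its polarization. Choose an allowed $\psi_1$ with $\psi_1(\xi)\neq0$. If $\psi_2$ and $\psi_3$ are allowed and kill the conjugates of $\xi$, we obtain
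\[ \sum_{\sigma\in G_n}\omega(\sigma)^{-2}\,\psi_1(\sigma\xi)\,\psi_2(\sigma\eta_n)\,\psi_3(\sigma\eta_n)=0. \]
By $(*)$, the diagonal bilinear form with coefficients $\omega(\sigma)^{-2}\psi_1(\sigma\xi)$ has bounded rank. But its coefficient is nonzero for each of the $p^{n-m}$ elements of $\Gal(F_n/F_m)$. This is a contradiction for large $n$.
\end{proof}

\begin{lem}\label{local}
If $x=\sum_{v\mid p}c_v\inv_v$ is degenerate, then the function $c=(c_v)$ is constant.
\end{lem}

\begin{proof}
For a prime $v\mid p$ of $F_m$, put $\bH_v=\varprojlim_k\bigoplus_{w\mid v}F_{k,w}^\times/p$, and put $\mathbf P=\bigoplus_v\bH_v$. Functions of $v$ act on $\mathbf P$ componentwise. Let $\langle\ ,\ \rangle_k$ be the sum of the Hilbert symbols above $p$ in $F_k$. The formula
\[ [a,b]=\varprojlim_k\sum_{\gamma\in\Gal(F_k/F_m)}\langle\gamma a_k,b_k\rangle_k\,\gamma^{-1} \]
defines a sesquilinear pairing $\mathbf P\times\mathbf P\to\Omega_0$, for which the $\bH_v$ are mutually orthogonal. By local duality and the local Euler characteristic formula, the pairing is perfect on each $\bH_v\otimes\cQ$, and this space has dimension $[F_{m,v}:\Qp]$. By Lemma \ref{free}(a) and Hilbert reciprocity, $\cL=\loc(\bH)\otimes\cQ$ is therefore its own orthogonal complement in $\mathbf P\otimes\cQ$. It is spanned by $\Omega\eta$. Hence $\sum c_v\inv_v$ is degenerate if and only if $c\cL\subseteq\cL$.

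The functions $c$ with this property form a $\cG$-stable algebra. If the lemma fails, this algebra contains an idempotent $e\neq0,1$. We replace $x$ by $\sum e_v\inv_v$. For any nonzero idempotent $e'$ of the algebra, $e'\cL$ has half the dimension of $e'\mathbf P\otimes\cQ$, and so it is nonzero. By Lemma \ref{free}(a), the algebra therefore contains neither the indicator function of the primes above $\bar\fp$ nor its complement. It follows that the $\cG$-translates of the support of $e$ cover all primes above $p$. Put
\[ J_1=\{\rho\in\Omega:(1-e)\loc(\rho\eta)=0\},\qquad J_2=\{\rho\in\Omega:e\loc(\rho\eta)=0\}. \]
We have just seen that $J_2\neq0$, and that the ideal of $\Omega$ generated by $J_1$ contains a power of $t$.

Take $\rho_1\in J_1$ and $\rho_2\in J_2$. The Frobenius element of $v$ in $\Gal(F_m(E[\ell])/F_m)=(\cO/\ell)^\times$ is the class of an element of $K^\times$ independent of $\ell$, namely the value at $v$ of the Hecke character of $E$. Let $\psi$ be allowed and kill these finitely many elements. Then all primes above $p$ split in $L_k/F_k$.

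Lift $\rho_1$ and $\rho_2$ to $\Fp\ps{\Gal(\bigcup L_k/K)}$, and put $a_k=\rho_1\epsilon_k$ and $b_k=\rho_2\epsilon_k$. By \eqref{norm}, the class $e\loc(b_k^D)$ is fixed by $\tau$. As the primes split, it comes from a unique class $\kappa_k\in\bigoplus_{w\mid p}F_{k,w}^\times/p$. These classes form an element $\kappa\in\mathbf P$. For every $\gamma\in\Gamma$, we deduce from \eqref{killed} and \eqref{norm} that
\[ 0=x_{L_k}(\gamma a_k\cup b_k^D)=\langle\gamma(\varphi-1)\rho_1\eta_k,\kappa_k\rangle_k. \]
Thus $(\varphi-1)[\rho_1\eta,\kappa]=0$. Since $\Omega_0$ is a domain, we get $[\rho_1\eta,\kappa]=0$, and in particular $\langle\rho_1\eta_n,\kappa_n\rangle_n=0$.

Apply Lemma \ref{kolyvagin} to $b_n$. It gives $\kappa_n=e\loc(\Nm\delta^{-1})$, and so $\langle\rho_1\eta_n,\Nm\delta\rangle_n=0$ because $\rho_1\in J_1$. The valuations of $\Nm\delta$ away from $p\ell$ are multiples of $p$. Hilbert reciprocity and \eqref{symbol} now yield
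\begin{equation}\label{quadratic}
\sum_{\sigma\in G_n}\omega(\sigma)^{-1}\,\psi(\sigma\rho_1\eta_n)\,\psi(\sigma\rho_2\eta_n)=0.
\end{equation}

Let $\Omega$ act on the functions on $G_n$ by translation. For the perfect pairing $(\phi,\phi')\mapsto\sum\omega(\sigma)^{-1}\phi(\sigma)\phi'(\sigma)$, the adjoint of $\rho$ is $\rho^\iota$, where $\sigma^\iota=\omega(\sigma)\sigma^{-1}$. By \eqref{quadratic} and $(*)$, multiplication by $\rho_1^\iota\rho_2+\rho_1\rho_2^\iota$ on $\Fp[G_n]$ has bounded rank. As $\Omega$ is free over $\Omega_0$, this forces $\rho_1^\iota\rho_2+\rho_1\rho_2^\iota=0$. We may replace $\rho_1$ by $\gamma\rho_1$ for a generator $\gamma$ of $\Gamma$. Comparing the two equations, we get $(\gamma^{-1}-\gamma)\rho_1^\iota\rho_2=0$, and so $\rho_1^\iota\rho_2=0$. This holds for all $\rho_1\in J_1$. Hence $\rho_2$ is killed by a power of $t$, and $J_2=0$. This is a contradiction.
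\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
The first assertion follows from Lemmas \ref{global}, \ref{local} and \ref{duality}(b). For each nonzero $x\in V_m^\vee$, we can therefore find norm compatible sequences $a$ and $b$, with $a_n\equiv1\pmod\Sigma$, such that
\[ \varprojlim_n\sum_{\gamma\in\Gal(F_n/F_m)}x_n(\gamma a_n\cup b_n)\,\gamma^{-1} \]
is a nonzero element of $\Omega_0$. Let $e(x)$ be its $t$-adic valuation. The matrix $\big(x_n(\gamma a_n\cup\gamma'b_n)\big)_{\gamma,\gamma'}$ represents multiplication by this element on $\Fp[t]/t^{p^{n-m}}$. So it has rank at least $p^{n-m}-e(x)$. Every element of $V_n^\vee$ is of the form $x_n$, and we may take $e_0=\max e(x)$.
\end{proof}

\section{On pseudo-nullity of fine Selmer groups}\label{pseudo}

We measure a set of $\Zp^d$-extensions of $F_n$ by the normalized Haar measure of the tuples in $\Hom(G_S(F_n),\Zp)^d$ which define its members.

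\begin{thm}\label{main}
There is an integer $n_0$, depending only on $K$, $\fp$ and $\ff$, with the following property. Let $n\geq n_0$ and $1\leq d\leq p^{n-n_0}$. Then the statements below hold for a set of $\Zp^d$-extensions $\cN/F_n$ of measure at least $1-p^{-p^{n-n_0}}$.

\smallskip
$(a)$ For every $R$ and every residually unipotent $T$, the module $Y_S(T/\cN)$ is finitely generated over $R$.

\smallskip
$(b)$ For all such $R$ and $T$, and for every pro-$p$ $p$-adic Lie extension $F_\infty/F_n$ with $\cN\subseteq F_\infty\subseteq F_S$, the module $Y_S(T/F_\infty)$ is finitely generated over $R\ps{\Gal(F_\infty/\cN)}$.

\smallskip
$(c)$ The primes above $p$ are finitely decomposed in $\cN$.
\end{thm}

\begin{proof}
Put $b=\dim V_m$, which is positive by Lemma \ref{duality}(b). We have $\Hom(G_S(F_n),\Zp)=H^1(X_{F_n},\Zp)$. Let $W$ be the image of this group in $H^1(X_{F_n},\Fp)$. Its codimension is at most $\dim H^2(X_{F_n},\Fp)$, and this is at most $b$ because $V_n$ maps onto $H^2(X_{F_n},\Fp)$.

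The map \eqref{onto} fails to be surjective exactly when there is a nonzero tuple $(x^{(1)},\dots,x^{(d)})\in(V_n^\vee)^d$ such that
\[ \sum_ix^{(i)}(a\cup y_i)=0\quad\text{for all }a\in H^1_\Sigma(F_n,\Fp). \]
Fix such a tuple. By Theorem \ref{rank}, these equations impose at least $p^{n-m}-e_0-b$ independent linear conditions on the image of $(y_1,\dots,y_d)$ in $W^d$. There are fewer than $p^{bd}$ tuples. So surjectivity fails on a set of measure at most
\[ p^{\,bd+b+e_0-p^{n-m}}. \]
If we choose $n_0$ with $p^{n_0-m}\geq2b+e_0+1$, this is at most $p^{-p^{n-n_0}}$. When \eqref{onto} is surjective, the $y_i$ are independent modulo $p$, and Lemma \ref{criterion} gives all three statements.
\end{proof}

\begin{cor}\label{conjB}
Let $n>n_0$, let $R$ be regular, and let $T$ be residually unipotent. Then $Y_S(T/F_\infty)$ is a pseudo-null $R\ps{\Gal(F_\infty/F_n)}$-module for every $S$-admissible extension $F_\infty/F_n$ containing $\tilde F_n$. It suffices that $F_\infty$ contain one of the $\Zp^2$-extensions given by Theorem \ref{main}.
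\end{cor}

\begin{proof}
Let $\cN\subseteq F_\infty$ be such a $\Zp^2$-extension. Put $G'=\Gal(F_\infty/\cN)$, and let $H\supset G'$ be the subgroup fixing some $\Zp$-extension of $F_n$ inside $\cN$. The module $Y_S(T/F_\infty)$ is finitely generated over the Noetherian ring $R\ps{G'}$, and $H/G'$ is infinite. So it is a finitely generated torsion $R\ps H$-module. Such a module is pseudo-null by Venjakob's criterion, in the form given in \cite[Lemma 5.1]{Lim}.
\end{proof}

\begin{cor}\label{ggc}
Let $n>n_0$. Then Greenberg's pseudo-nullity conjecture holds for every finite Galois $p$-extension $L$ of $F_n$ unramified outside $S$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $d=2$, $T=\Zp(1)$ and $F_\infty=\tilde L$. By (b), the module $Y_S(\Zp(1)/\tilde L)$ is pseudo-null over $\Zp\ps{\Gal(\tilde L/L)}$. It is the quotient of the unramified Iwasawa module by the submodule generated by the Frobenius elements above $p$. By (c), the decomposition groups above $p$ in $\Gal(\tilde L/L)$ have rank at least two, so this submodule is also pseudo-null.
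\end{proof}

\section{Some examples}\label{examples}

(a) Let $A$ be any elliptic curve over $\Q$ with a rational $p$-isogeny, where $p\geq5$. Let $K$ be any imaginary quadratic field in which $p$ splits. Take $\ff=M\bar\fp$, where $M$ is the prime-to-$p$ part of the conductor of $A$. The two characters occurring in $A[p]$ become trivial over $\Q(\mu_{Mp})\subseteq F_1$. Hence Conjecture B holds for $A$, for all large $n$, over each of the extensions
\[ \tilde F_n,\qquad\tilde F_n(A[p^\infty]),\qquad\tilde F_n\big(A[p^\infty],a_1^{1/p^\infty},\dots,a_r^{1/p^\infty}\big), \]
where the $a_i$ are any $S$-units of $F_n$. If one of these Galois groups has torsion, the assertion refers to a torsion-free open subgroup, and the proof of Corollary \ref{conjB} applies unchanged. For $X_1(11)$ and $p=5$, one may take $K=\Q(i)$ and $\ff=11\bar\fp$.

\medskip
(b) The same conclusion holds for an elliptic curve over $\Q$ with complex multiplication by $K$, at any prime $p\geq5$ which splits in $K$. Conjecture A is not needed for this.

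\medskip
(c) Let $T$ be attached to a modular form or to a Hida family. Suppose that its residual representation is reducible, or is induced from $K$. A character with values in $\bar{\mathbb F}_p^\times$ is tamely ramified at $p$, so $T$ is residually unipotent over $F_1$ for a suitable $\ff$. Theorem \ref{main} then applies with the same $n_0$ and the same extensions $\cN$ to $T$, to all its specializations, and to all their tensor powers. For the Hida family through Ramanujan's form of weight $12$ at $p=691$, one may take $\ff=\bar\fp$.

\medskip
(d) Let $L_0$ be any finite Galois $p$-extension of a finite abelian extension $F$ of $K$. Choose $\ff$ so that $F\subset\mathcal F$ and so that $L_0/F$ is unramified outside $S$. Then Greenberg's conjecture holds for $L_0F_n$ for all large $n$.

\section{Complement: On the failure of pseudo-nullity}\label{complement}

In Theorem \ref{main}, the set $S$ is fixed before $n$ is chosen. The next proposition shows that pseudo-nullity can fail when the base field is fixed first, even over abelian extensions and for modules coming from geometry. The use of inert primes goes back to Iwasawa \cite{Iw}. For an integer $a\geq1$, let $T_a$ be the extension of $\Zp$ by $\Zp(1)$ given by the Kummer class of $a$. This is the Tate module of the $1$-motive $[\Z\to\mathbb G_m]$, $1\mapsto a$.

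\begin{prop}
Let $p$ be odd, and let $F$ be an abelian extension of $\Q$ containing $\mu_p$. Let $F_\infty/F$ be any $\Zp^d$-extension with $d\geq2$ which contains the cyclotomic one. Then there is an integer $a$ such that $T_a$ satisfies Conjecture A over $F$, but $Y_S(T_a/F_\infty)$ is not pseudo-null. Here $S$ consists of the primes dividing $ap\infty$.
\end{prop}

\begin{proof}
Conjecture A holds for every $a$, by \cite{FW} and \cite[Theorem 3.5]{Lim}. Let $a$ be a product of $s$ distinct primes congruent to $-1$ modulo the conductor of $F$. The Frobenius elements in $\Gal(\tilde F/F)$ of the primes $v\mid a$ are fixed by complex conjugation. The fixed subgroup has rank one, since Leopoldt's conjecture holds for $F$. Hence their images in $G=\Gal(F_\infty/F)$ are all $p$-adic powers of one element $\gamma\notin G^p$. Put $\Lambda=\Zp\ps G$ and $\fq=(\gamma-\chi(\gamma))$, where $\chi$ is the cyclotomic character. This is a prime of height one.

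Let $\mathfrak X$ be the Galois group of the maximal abelian pro-$p$ extension of $F_\infty$ which is unramified outside $a$ and split above $p$. Class field theory gives an exact sequence
\[ \mathbf U\lra\bigoplus_{v\mid a}\Lambda/(\mathrm{Frob}_v-\Nm v)\lra\mathfrak X, \]
where $\mathbf U$ is the inverse limit of the $p$-completed groups of $p$-units. The module $\mathbf U$ is finitely generated and independent of $a$, while each summand maps onto $\Lambda/\fq$. Hence $\mathfrak X_\fq\neq0$ as soon as $s$ exceeds the number of generators of $\mathbf U$.

The module $W=T_a^\vee(1)$ is an extension of $\Qp/\Zp$ by $\mu_{p^\infty}$ with class $a^{\pm1}$. For a prime $w\mid a$ of $F_\infty$, we have $H^1(F_{\infty,w},\mu_{p^\infty})=a\otimes\Qp/\Zp$, and this group maps to zero in $H^1(F_{\infty,w},W)$. So $\Hom(\mathfrak X,\mu_{p^\infty})$ maps to the fine Selmer group of $W$, with kernel of $\Zp$-corank at most one. Dually, we get a map $Y_S(T_a/F_\infty)\to\mathfrak X(-1)$ with pseudo-null cokernel. The proposition follows.
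\end{proof}

\small
\begin{thebibliography}{LSSW}

\bibitem[CS]{CS} J. Coates and R. Sujatha, Fine Selmer groups of elliptic curves over $p$-adic Lie extensions, \emph{Math. Ann.} 331 (2005).

\bibitem[dS]{dS} E. de Shalit, \emph{Iwasawa Theory of Elliptic Curves with Complex Multiplication}, Academic Press, 1987.

\bibitem[FW]{FW} B. Ferrero and L. Washington, The Iwasawa invariant $\mu_p$ vanishes for abelian number fields, \emph{Ann. of Math.} 109 (1979).

\bibitem[Fu]{Fu} K. Fujiwara, A proof of the absolute purity conjecture (after Gabber), \emph{Adv. Stud. Pure Math.} 36 (2002).

\bibitem[GZ]{GZ} H. Geng and S. Zhai, On Greenberg's conjecture for elliptic curves, arXiv:2612.29268.

\bibitem[Gi]{Gi} R. Gillard, Fonctions $L$ $p$-adiques des corps quadratiques imaginaires et de leurs extensions ab\'eliennes, \emph{J. Reine Angew. Math.} 358 (1985).

\bibitem[Go]{Go} A. Goncharov, Euler complexes and geometry of modular varieties, \emph{Geom. Funct. Anal.} 17 (2008).

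\bibitem[Gr]{Gr} R. Greenberg, Iwasawa theory---past and present, \emph{Adv. Stud. Pure Math.} 30 (2001).

\bibitem[HS]{HS} Y. Hachimori and R. Sharifi, On the failure of pseudo-nullity of Iwasawa modules, \emph{J. Algebraic Geom.} 14 (2005).

\bibitem[Iw]{Iw} K. Iwasawa, On the $\mu$-invariants of $\Z_\ell$-extensions, in \emph{Number Theory, Algebraic Geometry and Commutative Algebra}, Kinokuniya, 1973.

\bibitem[Jh]{Jh} S. Jha, Fine Selmer group of Hida deformations over non-commutative $p$-adic Lie extensions, \emph{Asian J. Math.} 16 (2012).

\bibitem[KS]{KS} M. Kim and H.-S. Sun, Modular symbols and modular $L$-values with cyclotomic twists, preprint.

\bibitem[LSSW]{LSSW} E. Lecouturier, R. Sharifi, S.-C. Shih and J. Wang, Eisenstein cocycles for imaginary quadratic fields, arXiv:2504.19125.

\bibitem[LP]{LP} A. Lei and B. Palvannan, Codimension two cycles in Iwasawa theory and elliptic curves with supersingular reduction, \emph{Forum Math. Sigma} 7 (2019).

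\bibitem[Lie]{Lie} B. Liehl, On the group $SL_2$ over orders of arithmetic type, \emph{J. Reine Angew. Math.} 323 (1981).

\bibitem[Lim]{Lim} M. F. Lim, Notes on the fine Selmer groups, \emph{Asian J. Math.} 21 (2017).

\bibitem[MS]{MS} W. McCallum and R. Sharifi, A cup product in the Galois cohomology of number fields, \emph{Duke Math. J.} 120 (2003).

\bibitem[Mi]{Mi} J. S. Milne, \emph{Arithmetic Duality Theorems}, 2nd ed., 2006.

\bibitem[Oc]{Oc} Y. Ochi, A remark on the pseudo-nullity conjecture for fine Selmer groups of elliptic curves, \emph{Comment. Math. Univ. St. Pauli} 58 (2009).

\bibitem[OV]{OV} H. Oukhaba and S. Vigui\'e, On the $\mu$-invariant of Katz $p$-adic $L$ functions attached to imaginary quadratic fields and applications, arXiv:1311.3565.

\bibitem[Ru]{Ru} K. Rubin, The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields, \emph{Invent. Math.} 103 (1991).

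\bibitem[Sc]{Sc} L. Schneps, On the $\mu$-invariant of $p$-adic $L$-functions attached to elliptic curves with complex multiplication, \emph{J. Number Theory} 25 (1987).

\bibitem[Sh]{Sh} R. Sharifi, On Galois groups of unramified pro-$p$ extensions, \emph{Math. Ann.} 342 (2008).

\bibitem[SV]{SV} R. Sharifi and A. Venkatesh, Eisenstein cocycles in motivic cohomology, arXiv:2011.07241.

\bibitem[Va]{Va} L. N. Vaserstein, On the group $SL_2$ over Dedekind rings of arithmetic type, \emph{Math. USSR Sb.} 18 (1972).

\end{thebibliography}

\end{document}
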